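\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{The Efficiency Bound for Maximum Score Models\\ with One or Several Indexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The semiparametric information in Manski's binary choice model is zero, so classical efficiency theory does not say how accurate an estimator can be. We derive the bound that takes its place, for this model and for the multi-index single-crossing model. With $J$ indexes and H\"older smoothness $s>1$, the optimal rate is $n^{-s/(2s+J)}$ for any fixed number of covariates, and the Fisher information is replaced by the $q$-th power of an $L^q$ norm, where $q=2+J/s$. This quantity gives the exact local minimax probability of overshooting or undershooting a linear combination of the coefficients. The bound is attained by an asymptotically normal two-stage estimator whose nonparametric first stage need only be consistent, and it yields the shortest honest equal-tailed confidence intervals. In contrast with regular models, there is in general no estimator of the coefficient vector that is efficient for all linear combinations.

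\medskip
\noindent\textbf{Keywords:} maximum score, efficiency bound, multi-index model, thin-set identification, honest confidence interval
\end{abstract}

\section{Introduction}

Manski (1975, 1985) showed that the coefficients of the binary choice model
\[
y=\ind\{X'\theta\geq\epsilon\}
\]
can be estimated when all that is known about the error is $\mathrm{med}(\epsilon\mid X)=0$. His maximum score estimator converges at rate $n^{-1/3}$ (Kim and Pollard, 1990). Under smoothness of order $s$, the smoothed estimator of Horowitz (1992) converges at rate $n^{-s/(2s+1)}$, and Horowitz (1993) proved that this exponent is optimal. Several estimators now share the optimal exponent, but there is no efficiency bound against which to judge them: the usual information for $\theta$ is zero (Chamberlain, 1986).

Less is known when there are several indexes. In the \emph{multi-index single-crossing} model, a regression function $h$ of $X=(X_1,\dots,X_J)$ is restricted only by
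\begin{equation}\label{eq:misc}
\min_j X_j'\theta>0\ \Rightarrow\ h(X)>0,\qquad \max_j X_j'\theta<0\ \Rightarrow\ h(X)<0 .
\end{equation}
Such restrictions arise in panel multinomial choice (Gao and Li, 2020) and in network formation (Gao, Li and Xu, 2023). Gao, Xu and Xu (2020, GXX below) study a two-stage maximum score estimator, which inserts a nonparametric estimate of $h$ into a score criterion. For $J=1$ they give limit distributions with rates that worsen as the number $d$ of covariates grows. For $J\geq2$ they give bounds on the rate. They leave open a theory of distribution and inference that covers all $d$ and $s$. Chen, Gao and Wen (2025) propose a ReLU version of the criterion, and report the rate $n^{-s/(2s+1)}$ irrespective of $J$.

\bigskip

This paper determines the best accuracy attainable in these models, in both rate and constant. Write $\theta=(1,\beta')'$ and set
\[
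q:=2+J/s,\qquad r_n:=n^{-1/q}=n^{-s/(2s+J)} .
\]
The information about a change of $\beta$ in direction $\tau$ turns out to be
\begin{equation}\label{eq:I}
I(\tau):=\kappa\,L^{-J/s}\;\E\left[\frac{f(Z)}{\sigma^2(Z)}\,|G(Z)'\tau|^{q}\right].
\end{equation}
Here $Z$ collects the covariates whose coefficients are unknown. The functions $f$, $\sigma^2$ and $G$ are the conditional density of the indexes, the conditional variance of the outcome, and the sensitivity of $h$ to $\beta$, all evaluated where every index is zero. The number $L$ is the H\"older constant of $h$, and $\kappa$ depends only on $(s,J)$. For a linear combination $\ell'\beta$, let
\begin{equation}\label{eq:Lambda}
\Lambda(\ell):=\max\{\ell'\tau:\ I(\tau)\leq1\}.
\end{equation}
Our main result is that the local minimax probability of missing $\ell'\beta$ by $ar_n$ or more, taken on the worse of the two sides, is exactly
\[
\Phi\left(-\{a/\Lambda(\ell)\}^{q/2}\right).
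\]
With $q=2$ these formulas would have the form of Chamberlain's (1987) bound for conditional moment restrictions. To our knowledge the result is new even for binary choice. It has three further aspects.

First, the number of indexes determines the rate. For $J\geq2$, the rate $n^{-s/(2s+1)}$ cannot be attained uniformly near any interior point of the model, even when $h$ is smooth in all covariates.

Second, the number of covariates does not affect the rate. The efficient estimator is asymptotically normal for every $d$, $J$ and $s>1$. Its nonparametric first stage may converge arbitrarily slowly, and no smoothness in $Z$ is needed. It uses a different bandwidth for each observation.

Third, efficiency is specific to the target. Each linear combination can be estimated efficiently, but in general no estimator of $\beta$ is efficient for $\beta_1$, $\beta_2$ and $\beta_1+\beta_2$ together.

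\bigskip

The paper belongs to the literature on parameters identified on thin sets (Khan and Tamer, 2010). The closest result on rates is that of Chen and Gao (2025), who show that the minimax rate for an integral of a regression function over a submanifold is governed by its codimension. Our exponent is theirs for codimension $J$. We show that the inequalities \eqref{eq:misc} are no more informative, in the minimax sense, than the equality they imply on the set where all indexes vanish. Chen and Zhang (2015) use that equality as a local moment condition when $J=1$.

Our methods come from the theory of linear functionals over convex classes, where a hardest pair of regression functions yields both a lower bound and an optimal linear estimator (Donoho, 1994; Armstrong and Koles\'ar, 2018, 2020). The loss is that of Huber (1968). The kernel solves an optimal recovery problem of the kind studied by Leonov (1997) and Klemel\"a and Tsybakov (2001), and we split the sample as in Schick (1986). The convex theory does not apply directly here. The model is not convex, $\beta$ is a nonlinear functional of $h$, and the hardest pair has to satisfy \eqref{eq:misc} globally.

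\section{Efficiency in the Binary Choice Model}\label{sec:binary}

We begin with binary choice, where the bound is easiest to interpret. Thus $J=1$ in this section, although the notation and Lemma~\ref{lem:kernel} are stated for all $J$.

\subsection{Model Setup}

Let $X=(V,Z')'$ with $V\in\R$ and $Z\in\R^p$, where $p=d-1\geq1$. Normalize the coefficient of $V$ to one, and put
\[
y=\ind\{V+Z'\beta\geq\epsilon\},\qquad Y:=y-\tfrac12,\qquad h(v,z):=\E[Y\mid V=v,Z=z].
\]
We observe $n$ independent copies of $(Y,V,Z)$.

Fix $s>1$, and write $s=k+\gamma$ with $k$ an integer and $\gamma\in(0,1]$. For a function $\psi$ on a convex subset of $\R^J$, let
\[
[\psi]:=\sup_{t\neq u}\frac{\|D^k\psi(t)-D^k\psi(u)\|}{|t-u|^{\gamma}},
\]
where $\|\cdot\|$ is the operator norm. For $s=2$ this is the Lipschitz constant of the gradient. Put $b_n:=r_n^{1/s}$, so that $nb_n^Jr_n^2=1$.

Fix also $L>0$, $M>4$, a bounded open set $\cB\subset\R^p$, and an open interval $\cV$, possibly $\R$, in which $V$ takes its values.

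\begin{assumption}\label{as:bin}
We have $\beta\in\cB$, the eigenvalues of $\E[ZZ']$ are at least $1/M$, and for almost every $z$:
\begin{itemize}
\item[(a)] $h(v,z)$ has the sign of $t:=v+z'\beta$, and $|h(v,z)|\geq\min\{|t|,1\}/M$.
\item[(b)] $h(\cdot,z)$ is $M$-Lipschitz on $\cV$, and $[h(\cdot,z)]\leq L$.
\item[(c)] $|z|\leq M$, and $V$ has a conditional density on $\cV$ with $f(\cdot\mid z)\leq M$ and $[f(\cdot\mid z)]\leq M$. For each $\bar\beta\in\cB$, the closed unit ball around $-z'\bar\beta$ lies in $\cV$, and $f(-z'\bar\beta\mid z)\geq1/M$.
\end{itemize}
\end{assumption}

Every choice probability that satisfies (a) is generated by an error with conditional median zero: choose a conditional distribution function that equals $1/2$ at $0$ and $1/2+h(v,z)$ at $t$. The vector $Z$ may contain a constant and discrete components.

Let $\cP$ be the set of laws that satisfy the assumption, and let $\beta(P)$ be the coefficient under $P$. Convergence $P_n\to P_0$ always refers to total variation and to laws in $\cP$. We call $P_0$ \emph{interior} if it satisfies the assumption with some $M_0<M$ in place of $M$. No slack in $L$ is required, and $M$ will not enter the bound.

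\subsection{Asymptotic Theory}

Fix $\ell\neq0$ and $a>0$. The local risk of a sequence $T=(T_n)$ of estimators of $\ell'\beta$ is
\begin{equation}\label{eq:risk}
\mathcal R_\ell(T;P_0,a):=\sup_{P_n\to P_0}\ \limsup_{n\to\infty}\ \max_{\pm}\ P_n^n\Big(\pm\{T_n-\ell'\beta(P_n)\}\geq ar_n\Big).
\end{equation}
It is the worst one-sided error probability of the interval $T_n\pm ar_n$ near $P_0$.

An informal calculation suggests the answer. Evaluate the density and the slope where the index is zero:
\[
f(z):=f(-z'\beta\mid z),\qquad G(z):=z\,\partial_vh(-z'\beta,z).
\]
The variance of $Y$ at that point is $\sigma^2=1/4$. To move $\beta$ to $\beta+r_n\tau$, one must raise $h(\cdot,z)$ by about $r_nG(z)'\tau$ near its zero. Smoothness forces this bump to have width of order $b_n\lambda_\tau(z)$, where
\begin{equation}\label{eq:lambda}
\lambda_\tau(z):=\big(|G(z)'\tau|/L\big)^{1/s}.
\end{equation}
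The statistical cost of a bump is its squared height times its width, or times the $J$-th power of its width when there are $J$ indexes. Since the width depends on the height, the cost is proportional to $|G(z)'\tau|^{2+J/s}$. The next lemma describes the cheapest shape for the bump.

\begin{lem}[Optimal Kernel]\label{lem:kernel}
The problem
\[
\kappa:=\min\left\{\int_{\R^J}\psi^2:\ \psi(0)=1,\ [\psi]\leq1\right\}
\]
has a unique solution $\varphi$. It is bounded, and $\int e^{c|u|}|\varphi(u)|\,du<\infty$ for some $c>0$. The kernel $K:=2\varphi/(q\kappa)$ satisfies $\int K^2=4/(q^2\kappa)$ and
\begin{equation}\label{eq:bias}
\left|\int K\psi-\psi(0)\right|\leq\left(1-\frac2q\right)[\psi]\qquad\text{whenever }[\psi]<\infty .
\end{equation}
In particular $\int K=1$, and the moments of $K$ of orders $1,\dots,k$ vanish.
\end{lem}

For $J=1$ and $s=2$, $\varphi$ is a known quadratic spline; see Armstrong and Koles\'ar (2020). Lemma~\ref{lem:kernel} completes the definitions \eqref{eq:I} and \eqref{eq:Lambda}.

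\begin{thm}[Efficiency Bound for Binary Choice]\label{thm:bin}
Under Assumption~\ref{as:bin}, for every interior $P_0$, every $\ell\neq0$ and every $a>0$,
\[
\min_T\mathcal R_\ell(T;P_0,a)=\Phi\left(-\min_{\tau:\,\ell'\tau=a}\sqrt{4\kappa L^{-1/s}\,\E\big[f(Z)|G(Z)'\tau|^{2+1/s}\big]}\right).
\]
\end{thm}

The dual form of the bound shows why one bandwidth for all observations is not enough. Let $\|w\|_m$ be the $L^m$ norm for the measure $f\,dP_Z$, and let $q^*:=q/(q-1)$. By duality,
\[
\Lambda(\ell)=\left(\frac{L^{1/s}}{4\kappa}\right)^{1/q}\min\big\{\|w\|_{q^*}:\ \E[fwG]=\ell\big\}.
\]
Consider a kernel average with weight $w(z)$, kernel $K$ and a common bandwidth $\lambda b_n$. Its bias bound is proportional to $\lambda^s\|w\|_1$, and its standard deviation to $\lambda^{-1/2}\|w\|_2$. Optimizing over $\lambda$ gives the expression above with $\|w\|_1^{1-2/q}\|w\|_2^{2/q}$ in place of $\|w\|_{q^*}$. By H\"older's inequality this is strictly larger, unless $|w|$ is constant on its support. The smoothed maximum score estimator uses a common bandwidth, and its implicit weight is linear in $z$.

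\section{Efficiency in Multi-Index Single-Crossing Models}\label{sec:multi}

Now let $V\in\R^J$, and let $Z$ be a $J\times p$ matrix with rows $Z_j'$. The vector of indexes is $V+Z\beta$. The set $\cV$ is a product of open intervals, bounded or not. The outcome $Y$ takes values in a given set $\mathcal Y\subset[-1,1]$, and $h(v,z):=\E[Y\mid V=v,Z=z]$. For a unit vector $u\in\R^p$, define
\[
A_u(z):=\big(\min_j z_j'u\big)_+-\big(\min_j(-z_j'u)\big)_+ .
\]
This is nonzero exactly when moving $\beta$ in direction $u$ moves all indexes the same way.

\begin{assumption}\label{as:multi}
We have $\beta\in\cB$ and $\E[A_u(Z)^2]\geq1/M$ for all unit vectors $u$. For almost every $z$:
\begin{itemize}
\item[(a)] For $v\in\cV$ and $t:=v+z\beta$, with inequalities read coordinatewise,
\begin{align*}
t\geq0\ &\Rightarrow\ h(v,z)\geq\min\{t_1,\dots,t_J,1\}/M,\\
t\leq0\ &\Rightarrow\ h(v,z)\leq-\min\{-t_1,\dots,-t_J,1\}/M .
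\end{align*}
\item[(b)] $[h(\cdot,z)]\leq L$ on $\cV$.
\item[(c)] $\|z\|\leq M$, and $V$ has a conditional density on $\cV$ with $f(\cdot\mid z)\leq M$ and $[f(\cdot\mid z)]\leq M$. For each $\bar\beta\in\cB$, the closed unit ball around $-z\bar\beta$ lies in $\cV$, and $f(-z\bar\beta\mid z)\geq1/M$.
\item[(d)] The conditional law of $Y$ given $(v,z)$ is $M$-Lipschitz in $v$ for the total variation distance, and its variance at $v=-z\beta$ is at least $1/M$.
\end{itemize}
\end{assumption}

For $J=1$ and $\mathcal Y=\{\pm1/2\}$ this is Assumption~\ref{as:bin}. The condition on $A_u$ holds for some $M$ if, for example, $Z$ has a positive density near the origin. From now on $\cP$, interior points and the risk \eqref{eq:risk} refer to Assumption~\ref{as:multi}.

We call $v=-z\beta$ the \emph{corner}. By (a), $h$ vanishes there. Define
\[
f(z):=f(-z\beta\mid z),\quad \sigma^2(z):=\mathrm{Var}(Y\mid V=-z\beta,Z=z),\quad G(z):=z'\nabla_vh(-z\beta,z),
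\]
and define $I$, $\Lambda$ and $\lambda_\tau$ by \eqref{eq:I}, \eqref{eq:Lambda} and \eqref{eq:lambda}. Differentiating (a) at the corner gives $A_u(z)\,G(z)'u\geq A_u(z)^2/M$. Hence $I(\tau)>0$ for $\tau\neq0$. It follows that $I$ is strictly convex; it is also differentiable and homogeneous of degree $q$.

\subsection{Rate of Convergence}

The optimal rate can be reached without a first stage. Let $K_0$ be a bounded kernel supported in the unit ball of $\R^J$, with integral one and vanishing moments of orders $1,\dots,k$. Let $\cB_n$ be a maximal $r_n$-separated subset of $\cB$. Define
\begin{equation}\label{eq:pilot}
\tilde\beta\in\arg\min_{\bar\beta\in\cB_n}\ \sup_{|u|=1}|S_n(\bar\beta,u)|,\qquad
S_n(\bar\beta,u):=\frac1{nb_n^J}\sum_{i=1}^nA_u(Z_i)\,Y_i\,K_0\Big(\frac{V_i+Z_i\bar\beta}{b_n}\Big).
\end{equation}

\begin{thm}[Rate of Convergence]\label{thm:rate}
\leavevmode
\begin{itemize}
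\item[(i)] The coefficient $\beta(P)$ is identified, and $\sup_{P\in\cP}\E_P|\tilde\beta-\beta(P)|^2\leq Cr_n^2$ for a constant $C$.
\item[(ii)] Let $P_0$ be interior and $\tau\neq0$. Every neighborhood of $P_0$ in $\cP$ contains a law $Q$ and a sequence $P_n\to Q$, all with the covariate distribution of $P_0$, such that $\beta(P_n)=\beta(Q)+r_n\tau$ for large $n$ and $P_n^n$ is contiguous to $Q^n$.
\item[(iii)] Suppose further that the support of $Z$ is a compact box, and that under $P_0$ the function $h$ has bounded derivatives in $(v,z)$ up to order $k+1$. Then the regression functions in (ii) can be taken to have uniformly bounded H\"older norms of order $s$ in $(v,z)$ jointly.
\end{itemize}
\end{thm}

By contiguity, an estimator whose error is $o_p(r_n)$ under $Q$ has error of exact order $r_n$ under $P_n$. So for $J\geq2$, the rate $n^{-s/(2s+1)}$ can hold only non-uniformly, or in a smaller model.

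The design simulated by GXX shows where the analogy with one index fails. There $h=\Phi(t_1)\Phi(t_2)-1/4$, and the covariates are bounded. A parameter at distance $\delta$ from the truth violates \eqref{eq:misc} only where $|t|=O(\delta)$. That set has probability $O(\delta^2)$, and $h=O(\delta)$ on it. The population score criterion therefore changes by $O(\delta^3)$. Its Hessian is zero, rather than of rank $d-1$ as stated in their Lemma~5.

\subsection{An Efficient Two-Stage Estimator}

The first stage estimates
\[
\eta_P(z):=\big(f(z),\ \sigma^2(z),\ D_vh(-z\beta,z),\dots,D_v^kh(-z\beta,z)\big).
\]
For all $P\in\cP$, this vector lies in a fixed compact convex set $\mathcal N$ whose first two coordinates are at least $1/M$. We take $\eta_P(z)\in\mathcal N$ for every $z$, by an arbitrary choice on a null set.

\begin{assumption}[First Stage]\label{as:first}
The estimators $\tilde\beta$ and $\hat\eta(\cdot)$ take values in $\cB$ and $\mathcal N$. Along every sequence $P_n\to P_0$,
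\[
\tilde\beta-\beta(P_n)=O_p(r_n),\qquad\int|\hat\eta-\eta_{P_n}|\,dP_{n,Z}=o_p(1).
\]
\end{assumption}

This places no further restriction on the model.

\begin{lem}\label{lem:first}
If $P_n\to P_0$, then $\int|\eta_{P_n}-\eta_{P_0}|\,dP_{n,Z}\to0$. Assumption~\ref{as:first} is satisfied by \eqref{eq:pilot} together with the partition estimator of Appendix~\ref{app:first}.
\end{lem}

Fix $\zeta>0$; for a $95\%$ interval, $\zeta=1.96$. Let $K_n(u):=K(u)\ind\{|u|\leq b_n^{-1/2}\}$. Split the sample into two equal halves, dropping one observation if $n$ is odd. For each half $S$, compute $(\tilde\beta,\hat\eta)$ from the other half.

For $i\in S$, the vector $\hat\eta(Z_i)$ supplies estimates $\hat f_i$, $\hat\sigma_i^2$ and $\hat G_i$. It also supplies an estimate $\hat H_i(t)$ of the Taylor polynomial of degree $k$ of $h(\cdot,Z_i)$ at the corner, with $\hat H_i(0)=0$. Solve the convex program
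\[
\hat\tau:=\arg\max\{\ell'\tau:\ \hat I(\tau)\leq\zeta^2\},\qquad \hat I(\tau):=\frac{\kappa L^{-J/s}}{|S|}\sum_{i\in S}\frac{\hat f_i}{\hat\sigma_i^2}|\hat G_i'\tau|^q,
\]
with $\hat\tau:=0$ if there is no unique solution. Put $\hat a_S:=\ell'\hat\tau$, $\hat\lambda_i:=(|\hat G_i'\hat\tau|/L)^{1/s}$ and $\tilde t_i:=V_i+Z_i\tilde\beta$, and define
\begin{equation}\label{eq:est}
\hat T_S:=\ell'\tilde\beta+\frac{\kappa\hat a_S}{\zeta^2|S|b_n^J}\sum_{i\in S}\frac{\hat G_i'\hat\tau}{\hat\sigma_i^2}\,K_n\Big(\frac{\tilde t_i}{b_n\hat\lambda_i}\Big)\big\{Y_i-\hat H_i(\tilde t_i)\big\}.
\end{equation}
Terms with $\hat\lambda_i=0$ are zero. Let $\hat T_n$ and $\hat a_n$ be the averages of $\hat T_S$ and $\hat a_S$ over the two halves. Subtracting $\hat H_i$ removes the bias caused by the derivatives of the covariate density.

\begin{thm}[Asymptotic Distribution]\label{thm:dist}
Let Assumptions~\ref{as:multi} and \ref{as:first} hold, let $P_n\to P_0$, and put $a:=\Lambda(\ell)\zeta^{2/q}$, evaluated at $P_0$. Then $\hat a_n\to_pa$, and there are nonrandom $B_n$ such that
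\[
\frac{\hat T_n-\ell'\beta(P_n)}{r_n}-B_n\ \to_d\ N\left(0,\frac{4a^2}{q^2\zeta^2}\right),\qquad\limsup_n|B_n|\leq\left(1-\frac2q\right)a .
\]
\end{thm}

\subsection{The Efficiency Bound}

The lower bound rests on the following lemma, which embeds the bumps of Section~\ref{sec:binary} in the model. At $P_0$, define
\[
\psi_\tau(u,z):=G(z)'\tau\ \varphi\big(u/\lambda_\tau(z)\big),
\]
with $\psi_\tau(\cdot,z):=0$ if $G(z)'\tau=0$. Let $\Delta(\cdot)$ be the centered Gaussian process with covariance
\begin{equation}\label{eq:cov}
\Sigma(\tau,\bar\tau):=\E\left[\frac{f(Z)}{\sigma^2(Z)}\int\psi_\tau(u,Z)\psi_{\bar\tau}(u,Z)\,du\right].
\end{equation}
Note that $\Sigma(\tau,\tau)=I(\tau)$.

\begin{lem}[Least Favorable Sequences]\label{lem:lf}
Let $P_0$ be interior, and let $(\tau_j,x_j)\in\R^p\times[-1,1]$ be finitely many pairs. There are sequences $Q_n\to P_0$ and $P_{n,j}\to P_0$ in $\cP$, with $P_{n,j}\ll Q_n$, such that $\beta(P_{n,j})=\beta(P_0)+r_nx_j\tau_j$ for large $n$ and, jointly in $j$ under $Q_n^n$,
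\[
\log\frac{dP_{n,j}^n}{dQ_n^n}\ \to_d\ x_j\Delta(\tau_j)-\tfrac12x_j^2I(\tau_j).
\]
\end{lem}

\begin{thm}[Efficiency Bound]\label{thm:bound}
Under Assumption~\ref{as:multi}, for every interior $P_0$, every $\ell\neq0$ and every $a>0$,
\[
\min_T\mathcal R_\ell(T;P_0,a)=\Phi\left(-\{a/\Lambda(\ell)\}^{q/2}\right).
\]
For each $\zeta>0$, the estimator $\hat T$ attains this minimum at $a=\Lambda(\ell)\zeta^{2/q}$, at all interior $P_0$ simultaneously.
\end{thm}

The constant $\Lambda(\ell)$ also governs confidence intervals and squared error. For $\alpha\in(0,1/2)$, call a sequence of intervals \emph{honest} if, uniformly on each compact subset of $\cP$, the probability of missing $\ell'\beta$ on either given side is at most $\alpha+o(1)$. Define the local mean squared error
\[
\mathcal M(T;P_0):=\lim_{A\to\infty}\sup_{P_n\to P_0}\limsup_n\E_{P_n}\min\big\{r_n^{-2}(T_n-\ell'\beta(P_n))^2,A\big\}.
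\]

\begin{cor}\label{cor:ci}
Let $P_0$ be interior.
\begin{itemize}
\item[(i)] Take $\zeta=\Phi^{-1}(1-\alpha)$. The interval $\hat T_n\pm r_n\hat a_n$ is honest, and its half-length divided by $r_n$ converges in probability to $\Lambda(\ell)\zeta^{2/q}$ along every $P_n\to P_0$. If $\bar a<\Lambda(\ell)\zeta^{2/q}$, no honest interval has half-length at most $\bar ar_n$ with probability tending to one along every such sequence.
\item[(ii)] Let $m^*:=\frac{J}{2s+J}(2s/J)^{2/q}\Lambda(\ell)^2$. Every $T$ has $\mathcal M(T;P_0)\geq0.8\,m^*$. With $\zeta^2=2s/J$ we have $\mathcal M(\hat T;P_0)\leq m^*$.
\end{itemize}
\end{cor}

In a regular model $\Delta(\tau)$ is linear in $\tau$, which is why one estimator is efficient for every linear combination. Here the width of the bump depends on $\tau$, and linearity fails.

\begin{thm}[No Jointly Efficient Estimator]\label{thm:joint}
Let $P_0$ be interior, with $P_0(G(Z)'\tau=0)=0$ for every $\tau\neq0$. Let $\ell_1$ and $\ell_2$ be linearly independent, let $\ell_3=\ell_1+\ell_2$, and let $a_1,a_2,a_3>0$. There is no estimator sequence $\hat\beta$ such that $\ell_j'\hat\beta$ minimizes $\mathcal R_{\ell_j}(\cdot\,;P_0,a_j)$ for each $j=1,2,3$.
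\end{thm}

In binary choice the condition on $G$ holds if, for example, $Z$ consists of a constant and covariates that have a joint density.

\section{Conclusion}

In models defined by sign restrictions on $J$ indexes, the attainable accuracy is described by the $L^q$ information \eqref{eq:I}. It fixes the rate and the constant, and it prescribes the weights and bandwidths of an efficient estimator.

The results have limits. The constants $s$ and $L$ are taken as given, as is generally necessary for honest nonparametric inference (Low, 1997; Armstrong and Koles\'ar, 2018). The covariate density must be smooth in $V$. The bound is for the model defined by single crossing. For binary choice this is Manski's model itself, but a structural model that implies \eqref{eq:misc} may have other informative implications. Finally, the theory is asymptotic with $d$ fixed, and we have not studied finite-sample performance.

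\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Agmon, S. (1982): \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press.

Armstrong, T. B. and M. Koles\'ar (2018): ``Optimal inference in a class of regression models,'' \emph{Econometrica}, 86, 655--683.

Armstrong, T. B. and M. Koles\'ar (2020): ``Simple and honest confidence intervals in nonparametric regression,'' \emph{Quantitative Economics}, 11, 1--39.

Chamberlain, G. (1986): ``Asymptotic efficiency in semi-parametric models with censoring,'' \emph{Journal of Econometrics}, 32, 189--218.

Chamberlain, G. (1987): ``Asymptotic efficiency in estimation with conditional moment restrictions,'' \emph{Journal of Econometrics}, 34, 305--334.

Chen, S. and H. Zhang (2015): ``Binary quantile regression with local polynomial smoothing,'' \emph{Journal of Econometrics}, 189, 24--40.

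Chen, X. and W. Y. Gao (2025): ``Thin sets are not equally thin: Minimax learning of submanifold integrals,'' arXiv:2507.12673.

Chen, X., W. Y. Gao and L. Wen (2025): ``ReLU-based and DNN-based generalized maximum score estimators,'' arXiv:2511.19121.

Donoho, D. L. (1994): ``Statistical estimation and optimal recovery,'' \emph{Annals of Statistics}, 22, 238--270.

Donoho, D. L., R. C. Liu and B. MacGibbon (1990): ``Minimax risk over hyperrectangles, and implications,'' \emph{Annals of Statistics}, 18, 1416--1437.

Gao, W. Y. and M. Li (2020): ``Identification of semiparametric panel multinomial choice models with infinite-dimensional fixed effects,'' arXiv:2009.00085.

Gao, W. Y., M. Li and S. Xu (2023): ``Logical differencing in dyadic network formation models with nontransferable utilities,'' \emph{Journal of Econometrics}, 235, 302--324.

Gao, W. Y., S. Xu and K. Xu (2020): ``Two-stage maximum score estimator,'' arXiv:2009.02854.

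Horowitz, J. L. (1992): ``A smoothed maximum score estimator for the binary response model,'' \emph{Econometrica}, 60, 505--531.

Horowitz, J. L. (1993): ``Optimal rates of convergence of parameter estimators in the binary response model with weak distributional assumptions,'' \emph{Econometric Theory}, 9, 1--18.

Huber, P. J. (1968): ``Robust confidence limits,'' \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete}, 10, 269--278.

Khan, S. and E. Tamer (2010): ``Irregular identification, support conditions, and inverse weight estimation,'' \emph{Econometrica}, 78, 2021--2042.

Kim, J. and D. Pollard (1990): ``Cube root asymptotics,'' \emph{Annals of Statistics}, 18, 191--219.

Klemel\"a, J. and A. B. Tsybakov (2001): ``Sharp adaptive estimation of linear functionals,'' \emph{Annals of Statistics}, 29, 1567--1600.

Le Cam, L. (1986): \emph{Asymptotic Methods in Statistical Decision Theory}. Springer.

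Leonov, S. L. (1997): ``On the solution of an optimal recovery problem and its applications in nonparametric regression,'' \emph{Mathematical Methods of Statistics}, 6, 476--490.

Low, M. G. (1997): ``On nonparametric confidence intervals,'' \emph{Annals of Statistics}, 25, 2547--2554.

Manski, C. F. (1975): ``Maximum score estimation of the stochastic utility model of choice,'' \emph{Journal of Econometrics}, 3, 205--228.

Manski, C. F. (1985): ``Semiparametric analysis of discrete response: Asymptotic properties of the maximum score estimator,'' \emph{Journal of Econometrics}, 27, 313--333.

Schick, A. (1986): ``On asymptotically efficient estimation in semiparametric models,'' \emph{Annals of Statistics}, 14, 1139--1151.

van der Vaart, A. W. and J. A. Wellner (1996): \emph{Weak Convergence and Empirical Processes}. Springer.

\endgroup

\appendix
\section*{Appendix}
\section{Proofs}

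The letters $c$ and $C$ denote positive constants that do not depend on $n$ or $z$. Taylor polynomials have degree $k$.

\subsection{Lemmas on H\"older Functions}

We use two elementary facts. If the derivatives of $R$ of orders $0,\dots,k$ vanish at the origin, then
\begin{equation}\label{eq:rem}
\|D^jR(t)\|\leq[R]\,|t|^{s-j},\qquad 0\leq j\leq k .
\end{equation}
Consequently, on a unit ball, $[\psi]$ and the $L^2$ norm of $\psi$ together bound all derivatives of $\psi$ up to order $k$, because all norms on polynomials of degree $k$ are equivalent.

For $\delta\in(0,1]$, call a smooth radial function $\chi:\R^J\to[0,1]$ \emph{$\delta$-slow} if it is constant near the origin and $\|D^j\chi(t)\|\leq\delta|t|^{-j}$ for $1\leq j\leq k+1$. A smooth step function of $\delta'\log(|t|/\rho)$ is $\delta$-slow when $\delta'$ is small. So there are $\delta$-slow functions that pass from $1$ to $0$, or from $0$ to $1$, across an annulus with prescribed inner or outer radius.

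\begin{lem}\label{lem:cut}
\leavevmode
\begin{itemize}
\item[(i)] Let $R$ be defined on a convex neighborhood of the origin, with derivatives of orders $0,\dots,k$ vanishing at the origin. If $\chi$ is $\delta$-slow, then $[\chi R]\leq(1+C\delta)[R]$, where $C$ depends only on $(s,J)$.
\item[(ii)] Let $[\psi]<\infty$ on $\R^J$ and $\eps,\rho>0$. There is a compactly supported $\chi$ with values in $[0,1]$, equal to one for $|t|\leq\rho$, such that $[\chi\psi]\leq[\psi]+\eps$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We may take $[R]=1$. By the Leibniz rule and \eqref{eq:rem}, $D^k(\chi R)=\chi D^kR+E$, where $\|E(t)\|\leq C\delta|t|^\gamma$ and $\|DE(t)\|\leq C\delta|t|^{\gamma-1}$. Let $0<|t|\leq|u|$. Use the first bound if $|u-t|\geq|u|/2$ and the second otherwise. This gives $\|E(u)-E(t)\|\leq C\delta|u-t|^\gamma$. Since $\chi$ is radial,
\[
|\chi(u)-\chi(t)|\leq\delta\log(|u|/|t|)\leq(\delta/\gamma)\,|u-t|^\gamma|t|^{-\gamma}.
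\]
Therefore
\[
\|\chi(u)D^kR(u)-\chi(t)D^kR(t)\|\leq|u-t|^\gamma+|\chi(u)-\chi(t)|\,|t|^\gamma\leq(1+\delta/\gamma)|u-t|^\gamma .
\]

(ii) Write $\psi=H+R$, with $H$ the Taylor polynomial at zero. Let $\chi$ be $\delta$-slow, compactly supported, and equal to one for $|t|\leq\bar\rho$, where $\bar\rho\geq\max\{\rho,1\}$. Then $\|D^k(\chi H)\|\leq C_H$ and $\|D^{k+1}(\chi H)\|\leq C_H/\bar\rho$, so $[\chi H]\leq2C_H\bar\rho^{-\gamma}$. Apply (i) to $R$, with $\delta$ small and $\bar\rho$ large.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:kernel}}

\emph{Existence.} A dilated smooth bump is feasible. A minimizing sequence has uniformly bounded derivatives up to order $k$, so the Arzel\`a--Ascoli theorem and Fatou's lemma give a minimizer $\varphi$. It is unique by strict convexity. Its derivatives up to order $k$ are bounded, and $\kappa>0$. If $\psi(0)=x>0$, the function $\psi(x^{1/s}\,\cdot)/x$ has the same seminorm as $\psi$. Hence
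\begin{equation}\label{eq:scale}
[\psi]\leq1\quad\Rightarrow\quad\int\psi^2\geq\kappa|\psi(0)|^q .
\end{equation}

\emph{Decay.} We use exponential weights in the manner of Agmon (1982). Let $\omega:\R^J\to(0,1]$ be smooth, with $\|D^j\omega\|\leq\delta\omega$ for $1\leq j\leq k+1$. We claim that $[(1-\omega)\varphi]\leq1$ if $\delta$ is below a constant that depends only on $(s,J)$.

We have $D^k\{(1-\omega)\varphi\}=(1-\omega)D^k\varphi-E$, where $\|E\|+\|DE\|\leq C\delta\omega$. Take $t$ and $u$ with $\omega(t)\leq\omega(u)$. Since $\log\omega$ is $\delta$-Lipschitz,
\[
\omega(u)-\omega(t)\leq\omega(u)(\delta|u-t|)^\gamma,\qquad\|E(u)-E(t)\|\leq C\delta\,\omega(u)\min\{1,|u-t|\}.
\]
So the increment of $D^k\{(1-\omega)\varphi\}$ between $t$ and $u$ has norm at most
\[
\{1-\omega(u)+C\delta^\gamma\omega(u)\}\,|u-t|^\gamma ,
\]
which proves the claim.

Let $W(t):=\exp(\delta'\sqrt{1+|t|^2})$. For small $\delta'$, the claim applies to $\omega=xW/(N+W)$ for all $x\in(0,1]$ and $N>0$. By \eqref{eq:scale}, $\int(1-\omega)^2\varphi^2\geq\kappa(1-\omega(0))^q$, with equality at $x=0$. Differentiating at $x=0$ gives
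\[
2\int\frac{W}{N+W}\varphi^2\leq q\kappa\frac{W(0)}{N+W(0)} .
\]
Multiply by $N$ and let $N\to\infty$ to get $\int W\varphi^2<\infty$. The Cauchy--Schwarz inequality gives the stated decay.

\emph{The bias inequality.} Let $\mu:=\int\varphi$. The feasible set is convex, so $\int\varphi g\geq\kappa$ for every feasible $g\in L^2$. Let $\psi(0)=0$ and $[\psi]<1$. By Lemma~\ref{lem:cut}(ii), we may take $g=\chi(1\pm\psi)$ with $\chi=1$ on an arbitrarily large ball. Since $\psi$ grows at most polynomially, dominated convergence gives $\mu\pm\int\varphi\psi\geq\kappa$. By homogeneity,
\begin{equation}\label{eq:var}
\Big|\int\varphi\psi\Big|\leq(\mu-\kappa)[\psi]\qquad\text{whenever }\psi(0)=0 .
\end{equation}
In particular, the function $x\mapsto x^s\int\varphi(t)\{\varphi(t/x)-1\}\,dt$ on $(0,\infty)$ is at least $\kappa-\mu$, which is its value at $x=1$. Its derivative there must vanish:
\[
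0=s(\kappa-\mu)-\int\varphi(t)\,t'\nabla\varphi(t)\,dt=s(\kappa-\mu)+J\kappa/2 .
\]
So $\mu=q\kappa/2$ and $K=\varphi/\mu$. Dividing \eqref{eq:var} by $\mu$ gives \eqref{eq:bias}. \qed

\medskip
We record two consequences for the truncated kernel. By the exponential decay,
\begin{equation}\label{eq:tail}
\int|K-K_n|(u)\,(1+|u|)^m\,du=o(r_n)\qquad\text{for every }m .
\end{equation}
Next, let $R$ be a Taylor remainder on the unit ball with $[R]\leq L$. Uniformly in such $R$ and in bounded $\lambda\geq0$,
\begin{equation}\label{eq:localbias}
\Big|\int K_n(u)R(b_n\lambda u)\,du\Big|\leq\{(1-2/q)L\lambda^s+o(1)\}\,r_n .
\end{equation}
To see this, take a $\delta$-slow $\chi$ that equals one near zero and vanishes for $|t|\geq1/2$. Extended by zero, $\chi R$ has seminorm at most $(1+C\delta)L$ on $\R^J$. For large $n$ it agrees with $R$ at every point that enters the integral. Apply \eqref{eq:bias} and \eqref{eq:tail}, and then let $\delta\to0$.

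\subsection{Proof of Theorem~\ref{thm:rate}(i)}

Define $\Psi(\bar\beta,u):=\E[A_u(Z)\,h(-Z\bar\beta,Z)f(-Z\bar\beta\mid Z)]$, and let $\delta:=|\bar\beta-\beta|$. At $v=-z\bar\beta$ the index vector is $\delta zu_0$, where $u_0:=(\beta-\bar\beta)/\delta$. Since $\delta|A_{u_0}|$ is bounded, Assumption~\ref{as:multi}(a) gives $A_{u_0}(z)h(-z\bar\beta,z)\geq c\delta A_{u_0}(z)^2$. Also, $h$ is Lipschitz in $v$ and vanishes at the corner. Hence
\begin{equation}\label{eq:ident}
c|\bar\beta-\beta|\leq\sup_u|\Psi(\bar\beta,u)|\leq C|\bar\beta-\beta| .
\end{equation}
This proves identification. The product $hf$ has bounded seminorm on the unit ball around $-z\bar\beta$, so $|\E S_n-\Psi|\leq Cr_n$.

Let $D_n:=S_n-\E S_n$. Each summand of $S_n$ is nonzero with probability at most $Cb_n^J$, and $A_u$ is Lipschitz in $u$. For $m\geq2$, Rosenthal's inequality gives
\[
\E|D_n(\bar\beta,u)-D_n(\bar\beta,\bar u)|^m\leq C|u-\bar u|^m\big\{(nb_n^J)^{-m/2}+(nb_n^J)^{1-m}\big\}\leq C|u-\bar u|^mr_n^m .
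\]
In the same way $\E|D_n(\bar\beta,u)|^m\leq Cr_n^m$. Take $m=p+3$, and let $N(\bar\beta):=\sup_u|D_n(\bar\beta,u)|$. Chaining over the sphere (van der Vaart and Wellner, 1996, Corollary 2.2.5) gives $\E N(\bar\beta)^m\leq Cr_n^m$.

Choose $\beta^\circ\in\cB_n$ within $r_n$ of $\beta$. If $\tilde\beta=\bar\beta$, then \eqref{eq:ident} implies $c|\bar\beta-\beta|\leq Cr_n+N(\bar\beta)+N(\beta^\circ)$. By Markov's inequality, for a large constant $C_0$ and $|\bar\beta-\beta|\geq C_0r_n$, this event has probability at most $C(r_n/|\bar\beta-\beta|)^m$. Therefore
\[
r_n^{-2}\,\E|\tilde\beta-\beta|^2\leq C_0^2+C\sum_{\bar\beta\in\cB_n:\ |\bar\beta-\beta|\geq C_0r_n}\Big(\frac{r_n}{|\bar\beta-\beta|}\Big)^{p+1}.
\]
The sum is bounded because $\cB_n$ is $r_n$-separated in $\R^p$. All constants are uniform over $\cP$. \qed

\subsection{Proof of Lemma~\ref{lem:lf}}

Write $\beta_0:=\beta(P_0)$ and $t:=v+z\beta_0$. Fix $M_1\in(M_0,M)$ and a small $\eps>0$. Constants may depend on $\eps$ until the end of the proof. The law of $(V,Z)$ is never changed. We verify the first line of Assumption~\ref{as:multi}(a) only, since the second is symmetric.

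\emph{Step 1: making the inequalities strict.} At the corner $Y$ has mean zero and positive variance, so $\mathcal Y$ contains points $y_-<0<y_+$. Let $P_*$ be the law under which $Y\in\{y_-,y_+\}$ has conditional mean $h_*:=c_*\tanh(t_1+\dots+t_J)$. Take $c_*>0$ so small that $[h_*]\leq L/2$ and $|h_*|\leq\min\{|y_-|,y_+\}/2$.

Put $P^{(1)}:=(1-\eps)P_0+\eps P_*$, with conditional mean $h^{(1)}$ and conditional variance $\varsigma^2(v,z)$. For small $\eps$ this law satisfies Assumption~\ref{as:multi} with constant $M_1$. In addition, $\varsigma^2$ is bounded away from zero on all of $\cV$, $[h^{(1)}]\leq(1-\eps/2)L$, and for some $c_1>0$,
\begin{equation}\label{eq:strict}
t\geq0\quad\Rightarrow\quad h^{(1)}(v,z)\geq\min\{t_1,\dots,t_J,1\}/M_1+2c_1\min\{|t|,1\}.
\end{equation}
Let $g_\eps(z):=\nabla_vh^{(1)}(-z\beta_0,z)$ and $G_\eps(z):=z'g_\eps(z)$. Differentiating \eqref{eq:strict} at the corner gives
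\begin{equation}\label{eq:strictgrad}
g_\eps(z)'t\geq\min_jt_j/M_1+2c_1|t|\qquad\text{for }t\geq0 .
\end{equation}

For a function $\bar h$, define $P[\bar h]$ by
\begin{equation}\label{eq:tilt}
\frac{dP[\bar h]}{dP^{(1)}}:=1+\frac{(\bar h-h^{(1)})(Y-h^{(1)})}{\varsigma^2}.
\end{equation}
The functions $h^{(1)}$ and $1/\varsigma^2$ are bounded and Lipschitz in $v$. So there is $\eps_1>0$ with the following property. If $\bar h-h^{(1)}$ and its gradient in $v$ are bounded by $\eps_1$, then \eqref{eq:tilt} is within $\eps$ of one, and $P[\bar h]$ is a law with regression function $\bar h$. Moreover $P[\bar h]$ satisfies Assumption~\ref{as:multi}(d) with constant $M$, at every $\beta$ sufficiently close to $\beta_0$.

\emph{Step 2: flattening near the corner.} Write $h^{(1)}=H+R$, where $H$ is the Taylor polynomial in $t$ at zero. Let $\chi$ be $\delta$-slow, equal to one for $|t|\geq\rho$ and to zero for $|t|\leq\rho_0$, where $0<\rho_0<\rho<1$. Set $h^{(2)}:=H+\chi R$.

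For small $\delta$, Lemma~\ref{lem:cut}(i) gives $[h^{(2)}]\leq(1-\eps/4)L$. By \eqref{eq:rem},
\[
|h^{(2)}-h^{(1)}|\leq C\rho^{s-1}\min\{|t|,1\},\qquad|\nabla_v(h^{(2)}-h^{(1)})|\leq C\rho^{s-1}.
\]
Choose $\rho$ so that $C\rho^{s-1}\leq\min\{c_1,\eps_1/2\}$. Then $h^{(2)}$ satisfies \eqref{eq:strict} with $c_1$ in place of $2c_1$, and $Q:=P[h^{(2)}]\in\cP$.

\emph{Step 3: adding the bump.} By Lemma~\ref{lem:cut}(ii) and a slight dilation, there is a compactly supported $\varphi_\eps$ with $\varphi_\eps(0)=1$, $[\varphi_\eps]\leq1$ and $\|\varphi_\eps-\varphi\|_{L^2}\leq\eps$. For a pair $(\tau,x)$, set
\[
\beta_n:=\beta_0+r_nx\tau,\qquad\lambda_\eps(z):=\{(|G_\eps(z)'\tau|+\eps)/L\}^{1/s},
\]
and define
\begin{equation}\label{eq:hn}
h_n(v,z):=h^{(2)}(v,z)-h^{(2)}(-z\beta_n,z)\ \varphi_\eps\Big(\frac{v+z\beta_n}{b_n\lambda_\eps(z)}\Big).
\end{equation}
Then $h_n(-z\beta_n,z)=0$. Uniformly in $z$, the height of the bump is
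\[
-h^{(2)}(-z\beta_n,z)=r_nxG_\eps(z)'\tau+o(r_n).
\]
So for large $n$ the bump has seminorm at most $L$. It is supported in $\{|t|\leq Cb_n\}$, and its $j$-th derivative is $O(b_n^{s-j})$ for $j\leq k$.

\emph{Step 4: $P[h_n]\in\cP$ for large $n$.} We have $\beta_n\in\cB$ because $\cB$ is open. Part (d) follows from Step 1, since the bump and its gradient tend to zero uniformly.

For (b), consider two points of $\cV$. If both have $|t|\leq\rho_0$, only the bump contributes to the increment of $D^kh_n$, because $h^{(2)}$ is a polynomial of degree $k$ there. If neither lies in the support of the bump, only $h^{(2)}$ contributes. In the remaining case the points are at least $\rho_0/2$ apart. The contribution $O(b_n^\gamma)$ of the bump is then absorbed by the slack $\eps L/4$. Hence $[h_n]\leq L$.

For (a), suppose that $\bar t:=v+z\beta_n\geq0$. On the ball $|\bar t|\leq\sqrt{r_n}$, the gradient of $h_n$ is $g_\eps(z)+o(1)$ uniformly. There $h_n=g_\eps(z)'\bar t+o(|\bar t|)$, and (a) follows from \eqref{eq:strictgrad}. If $|\bar t|>\sqrt{r_n}$, let $v^+$ be the coordinatewise maximum of $v$ and $-z\beta_0$. It lies in $\cV$, because $\cV$ is a product of intervals. It satisfies $v^++z\beta_0\geq0$ and $|v^+-v|\leq Cr_n$. Hence
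\[
h_n(v,z)\geq h^{(2)}(v^+,z)-Cr_n\geq\min\{\bar t_1,\dots,\bar t_J,1\}/M_1+c_1\sqrt{r_n}-Cr_n ,
\]
and (a) holds for large $n$.

\emph{Step 5: likelihood ratios.} We have $dP[h_n]/dQ=1+U_n$, where
\[
U_n=\frac{(h_n-h^{(2)})(Y-h^{(1)})}{\varsigma^2\;dQ/dP^{(1)}},\qquad\E_QU_n=0,\qquad|U_n|\leq Cr_n .
\]
On the support of the bump, $dQ/dP^{(1)}\to1$ uniformly. Let $\bar U_n$ belong to a second pair $(\bar\tau,\bar x)$. Substitute $t=b_nu$, and use $nb_n^Jr_n^2=1$ and $r_n/b_n\to0$. This gives
\[
n\,\E_Q[U_n\bar U_n]\to x\bar x\,\Sigma_\eps(\tau,\bar\tau),
\]
where $\Sigma_\eps$ is \eqref{eq:cov} with $G_\eps$, $\varsigma^2(-z\beta_0,z)$, $\varphi_\eps$ and $\lambda_\eps$ in place of $G$, $\sigma^2$, $\varphi$ and $\lambda_\tau$.

Since $U_n\to0$ uniformly,
\[
\sum_{i=1}^n\log(1+U_{n,i})=\sum_{i=1}^nU_{n,i}-\tfrac12n\E_QU_n^2+o_p(1).
\]
The Lindeberg theorem gives the asserted joint limit, with $\Sigma_\eps$ in place of $\Sigma$.

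As $\eps\to0$, dominated convergence gives $\Sigma_\eps\to\Sigma$. All the laws constructed are within $2\eps$ of $P_0$. Letting $\eps=\eps_n\to0$ slowly enough completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:rate}(ii) and (iii)}

Use the preceding construction without Step 2, so that $h^{(2)}=h^{(1)}$ and $Q=P^{(1)}$. In \eqref{eq:hn} take $x=1$, replace $\varphi_\eps$ by a smooth compactly supported function that equals one at zero, and replace $\lambda_\eps$ by a constant. If that constant is large, the bump has seminorm at most $\eps L/2$, which gives (b). The rest of Step 4 is unchanged. Put $P_n:=P[h_n]$ for large $n$, and $P_n:=Q$ otherwise. The second moment of $dP_n^n/dQ^n$ is $(1+\E_QU_n^2)^n=O(1)$, which gives contiguity.

Under the conditions of (iii), $h^{(1)}$ has bounded derivatives in $(v,z)$ up to order $k+1$. The height of the bump is $h^{(1)}(-z\beta_0,z)-h^{(1)}(-z\beta_n,z)$. Its derivatives in $z$ are $O(r_n)$ up to order $k$, and $O(1)$ at order $k+1$. So the derivatives of the bump in $(v,z)$ of order $j\leq k+1$ are $O(b_n^{s-j})$. Over a distance $\delta$, its $k$-th derivative changes by at most $C\min\{b_n^\gamma,b_n^{\gamma-1}\delta\}\leq C\delta^\gamma$. \qed

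\subsection{Proof of Lemma~\ref{lem:first}}\label{app:first}

Let $m_l(v,z):=\E[Y^l\mid v,z]f(v\mid z)$. Let $F_P(z)$ list the derivatives $D_v^jm_l(-z\beta,z)$ for $l\in\{0,1\}$ and $j\leq k$, and for $l=2$ and $j=0$. These vectors lie in a fixed compact convex set on which $m_0\geq1/M$. By the quotient rule, $\eta_P$ is a fixed Lipschitz function of $F_P$. It therefore suffices to treat $F_P$, projecting estimates onto the relevant compact sets.

Let $N$ be a smooth density supported in the unit ball, and put $N_g:=g^{-J}N(\cdot/g)$. Let $W_{g,\bar\beta}$ list the variables $(-1)^jY^lD^jN_g(V+Z\bar\beta)$ for the same pairs $(l,j)$. Integration by parts gives, uniformly over $\cP$, $\bar\beta\in\cB$ and $g\leq1$,
\begin{equation}\label{eq:W}
\big|\E_P[W_{g,\bar\beta}\mid Z]-F_P(Z)\big|\leq C\big(g+|\bar\beta-\beta(P)|\big)^\gamma .
\end{equation}

\emph{Continuity.} Let $P_n\to P_0$, and write $\beta_n:=\beta(P_n)$. For a fixed sample size $m$ we have $P_n^m\to P_0^m$. By Theorem~\ref{thm:rate}(i), the expectation of the bounded estimator \eqref{eq:pilot} under $P^m$ is within $Cr_m$ of $\beta(P)$. So $\limsup_n|\beta_n-\beta_0|\leq2Cr_m$ for every $m$, and $\beta_n\to\beta_0$.

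For fixed $g$, the variable $W_{g,\beta_0}$ is bounded. Convergence in total variation implies that bounded versions of its conditional expectations given $Z$, under $P_n$ and under $P_0$, differ by $o(1)$ in $L^1(P_{n,Z})$. Combining this with \eqref{eq:W} and letting $g\to0$ gives $\int|F_{P_n}-F_{P_0}|\,dP_{n,Z}\to0$.

\emph{The estimator.} Take $g=1/\log n$, and partition $\R^{J\times p}$ into dyadic cubes with side of order $1/\log n$. Let $\hat F(z)$ be the average of $W_{g,\tilde\beta}$ over the observations whose $Z_i$ lies in the cube containing $z$, and zero if there are none.

Replacing $\tilde\beta$ by $\beta_n$ changes $\hat F$ by at most $Cg^{-J-k-1}|\tilde\beta-\beta_n|=o_p(1)$. The size of $W_{g,\beta_n}$ and the number of cubes that meet $\{\|z\|\leq M\}$ are bounded by powers of $\log n$. So cubes of probability below $n^{-1/2}$ are negligible in $L^1$, and Chebyshev's inequality applies on each of the others. Together with \eqref{eq:W}, this shows that $\hat F-\E_{P_n}[F_{P_n}(Z)\mid\text{cube}]$ is $o_p(1)$ in $L^1(P_{n,Z})$.

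Finally, let $\bar F$ be a fixed dyadic step function. Conditional expectation is a contraction, so for large $n$,
\[
\int\big|\E_{P_n}[F_{P_n}\mid\text{cube}]-F_{P_n}\big|\,dP_{n,Z}\leq2\int|F_{P_n}-\bar F|\,dP_{n,Z}\to2\int|F_{P_0}-\bar F|\,dP_{0,Z}.
\]
The limit can be made arbitrarily small by the choice of $\bar F$. \qed

\subsection{Proof of Theorem~\ref{thm:dist}}

In this proof $f(z)$, $\sigma^2(z)$, $G(z)$ and $I$ refer to $P_0$. The objects $h_n$, $f_n(\cdot\mid z)$, $G_n$ and $\beta_n$ refer to $P_n$.

\emph{Step 1: the optimal weights.} Let $\tau_*$ maximize $\ell'\tau$ subject to $I(\tau)\leq\zeta^2$. It is unique, with $\ell'\tau_*=a$ and $I(\tau_*)=\zeta^2$. The first-order condition and Euler's identity give
\begin{equation}\label{eq:foc}
\ell=\frac{a}{q\zeta^2}\nabla I(\tau_*).
\end{equation}
Put $\lambda:=\lambda_{\tau_*}$ and $w:=(\kappa a/\zeta^2)\,\lambda^J\,G'\tau_*/\sigma^2$. Then \eqref{eq:foc} says $\E[fwG]=\ell$. Since $L\lambda^s=|G'\tau_*|$, we obtain
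\begin{equation}\label{eq:ids}
\E[fwG]=\ell,\qquad\E[f|w|L\lambda^s]=a,\qquad\E[f\sigma^2w^2\lambda^{-J}]=\kappa a^2/\zeta^2 ,
\end{equation}
where the integrands are zero if $\lambda=0$.

Fix a half $S$. Let $\cF$ be generated by the other half and by $(Z_i)_{i\in S}$. By Assumption~\ref{as:first}, Lemma~\ref{lem:first} and Markov's inequality, the average over $S$ of $|\hat\eta(Z_i)-\eta_{P_0}(Z_i)|+|\eta_{P_n}(Z_i)-\eta_{P_0}(Z_i)|$ is $o_p(1)$. Hence $\hat I\to_pI$ uniformly on the unit sphere. Homogeneity and uniqueness of $\tau_*$ give $\hat\tau\to_p\tau_*$ and $\hat a_S\to_pa$.

Define $\hat w_i:=(\kappa\hat a_S/\zeta^2)\hat\lambda_i^J\hat G_i'\hat\tau/\hat\sigma_i^2$. With probability tending to one, all $\hat w_i$ and $\hat\lambda_i$ are bounded by a constant, and we work on that event. The averages of $|\hat w_i-w(Z_i)|$ and $|\hat\lambda_i-\lambda(Z_i)|$ are $o_p(1)$. We can write
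\[
\hat T_S=\ell'\tilde\beta+\frac1{|S|}\sum_{i\in S}\xi_i,\qquad\xi_i:=\frac{\hat w_i}{(b_n\hat\lambda_i)^{J}}K_n\Big(\frac{\tilde t_i}{b_n\hat\lambda_i}\Big)\{Y_i-\hat H_i(\tilde t_i)\}.
\]

\emph{Step 2: the conditional mean.} Let $\tilde v_i:=-Z_i\tilde\beta$ and $e_i(t):=h_n(\tilde v_i+t,Z_i)-\hat H_i(t)$. Then
\[
\E[\xi_i\mid\cF]=\hat w_i\int K_n(u)\,e_i(b_n\hat\lambda_iu)\,f_n(\tilde v_i+b_n\hat\lambda_iu\mid Z_i)\,du .
\]
Only arguments with $|b_n\hat\lambda_iu|\leq Cb_n^{1/2}$ enter. Put $\delta_i:=\max_{0\leq j\leq k}\|D^je_i(0)\|$. Its average over $S$ is $o_p(1)$. Expanding both factors shows that
\[
e_i(t)\{f_n(\tilde v_i+t\mid Z_i)-f_n(\tilde v_i\mid Z_i)\}=\pi_i(t)+O(\delta_i|t|^s+|t|^{s+1}),
\]
where $\pi_i$ is a polynomial of degree at most $k$ with bounded coefficients and no constant term. By Lemma~\ref{lem:kernel} and \eqref{eq:tail}, uniformly in $i$,
\begin{equation}\label{eq:mean1}
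\E[\xi_i\mid\cF]=\hat w_if_n(\tilde v_i\mid Z_i)\int K_n(u)e_i(b_n\hat\lambda_iu)\,du+O(r_n\delta_i)+o(r_n).
\end{equation}

Let $R_n(t,z)$ be the Taylor remainder of $h_n(-z\beta_n+t,z)$ at $t=0$, and put $\rho_n(u,z):=R_n(b_nu,z)/r_n$. By \eqref{eq:rem}, $|\rho_n|\leq L|u|^s$ and $|\nabla_u\rho_n|\leq L|u|^{s-1}$. Let $x_i:=Z_i(\beta_n-\tilde\beta)/b_n$. Since $s>1$, $\max_i|x_i|=O_p(r_n/b_n)=o_p(1)$.

The function $u\mapsto e_i(b_n\hat\lambda_iu)-r_n\rho_n(x_i+\hat\lambda_iu,Z_i)$ is a polynomial of degree at most $k$ with bounded coefficients. Therefore
\[
\int K_n(u)e_i(b_n\hat\lambda_iu)\,du=e_i(0)+r_n\Big\{\int K_n(u)\rho_n(x_i+\hat\lambda_iu,Z_i)\,du-\rho_n(x_i,Z_i)\Big\}+o(r_n).
\]
Here $e_i(0)=G_n(Z_i)'(\beta_n-\tilde\beta)+o_p(r_n)$ uniformly in $i$. By the gradient bound, when $|x_i|\leq1$ the term in braces equals
\[
\int K_n(u)\rho_n(\lambda(Z_i)u,Z_i)\,du+O\big(|x_i|+|\hat\lambda_i-\lambda(Z_i)|\big).
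\]
Insert these expressions into \eqref{eq:mean1} and average. By \eqref{eq:ids}, the average of $\hat w_if_n(\tilde v_i\mid Z_i)G_n(Z_i)$ is $\ell+o_p(1)$. The law of large numbers for bounded arrays then gives
\begin{equation}\label{eq:mean2}
\frac1{|S|}\sum_{i\in S}\E[\xi_i\mid\cF]=\ell'(\beta_n-\tilde\beta)+r_nB_n+o_p(r_n),
\end{equation}
where
\[
B_n:=\E_{P_n}\Big[f(Z)w(Z)\int K_n(u)\rho_n(\lambda(Z)u,Z)\,du\Big].
\]
By \eqref{eq:localbias} and \eqref{eq:ids}, $|B_n|\leq(1-2/q)a+o(1)$.

\emph{Step 3: the noise.} Put $u_i:=(V_i+Z_i\beta_n)/b_n$, and define
\[
\hat\Omega_i(u):=\hat w_i\hat\lambda_i^{-J}K_n(u/\hat\lambda_i),\qquad\Omega_i(u):=w(Z_i)\lambda(Z_i)^{-J}K_n(u/\lambda(Z_i)).
\]
These functions are uniformly bounded, because the weights contain the factor $\lambda^J$. We have $\xi_i=b_n^{-J}\hat\Omega_i(u_i-x_i)\{Y_i-\hat H_i(\tilde t_i)\}$. Let $\xi_i^\circ:=b_n^{-J}\Omega_i(u_i)Y_i$. Since $\hat H_i(\tilde t_i)=O(b_n^{1/2})$ on the support of the kernel,
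\[
\E[(\xi_i-\xi_i^\circ)^2\mid\cF]\leq Cb_n^{-J}\big\{\|\hat\Omega_i(\cdot-x_i)-\Omega_i\|_{L^2}^2+b_n\big\}.
\]
The map $(g,x)\mapsto g\,K\big((\cdot-x)/(|g|/L)^{1/s}\big)$ is continuous from $\R\times\R^J$ into $L^2$, including at $g=0$. It is thus uniformly continuous on bounded sets. Also $K_n\to K$ in $L^2$. By Step 1, the term in braces therefore has average $o_p(1)$. The conditional Chebyshev inequality and $nb_n^J=r_n^{-2}$ give
\[
\frac1{|S|}\sum_{i\in S}\big(\xi_i-\E[\xi_i\mid\cF]\big)=\frac1{|S|}\sum_{i\in S}\big(\xi_i^\circ-\E[\xi_i^\circ\mid Z_i]\big)+o_p(r_n).
\]

Add \eqref{eq:mean2} and average over the two halves:
\[
\frac{\hat T_n-\ell'\beta_n}{r_n}=B_n+\frac1{nr_n}\sum_{i=1}^n\big(\xi_i^\circ-\E[\xi_i^\circ\mid Z_i]\big)+o_p(1).
\]
The normalized summands are independent, centered, and bounded by $C/(nr_nb_n^J)=Cr_n$. Since $\E[\xi_i^\circ\mid Z_i]$ is bounded, the variance of the sum is
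\[
b_n^J\,\E[(\xi_i^\circ)^2]+o(1)\ \to\ \E[f\sigma^2w^2\lambda^{-J}]\int K^2=\frac{4a^2}{q^2\zeta^2}.
\]
This uses Assumption~\ref{as:multi}(d), Lemma~\ref{lem:first} and \eqref{eq:ids}. The Lindeberg theorem completes the proof. \qed

\subsection{Proofs of Theorems~\ref{thm:bound} and \ref{thm:bin}}\label{app:bound}

Given $a$, put $\zeta:=\{a/\Lambda(\ell)\}^{q/2}$. By Theorem~\ref{thm:dist},
\[
\mathcal R_\ell(\hat T;P_0,a)\leq\Phi\Big(-\frac{a-(1-2/q)a}{2a/(q\zeta)}\Big)=\Phi(-\zeta).
\]

For the lower bound, apply Lemma~\ref{lem:lf} to the pairs $(\tau_*,\pm1)$. This gives laws $P_n^\pm$ with $\ell'\beta(P_n^\pm)=\ell'\beta_0\pm ar_n$. The likelihood ratios $\mathcal L_n^\pm$ of the sample with respect to $Q_n^n$ converge jointly in distribution to $\exp(\pm\Delta-\zeta^2/2)$, where $\Delta\sim N(0,\zeta^2)$.

For any estimator, let $E_n:=\{T_n\geq\ell'\beta_0\}$. Under $P_n^-$, the event $E_n$ is an overshoot by at least $ar_n$. Under $P_n^+$, its complement implies an undershoot by at least $ar_n$. The sum of these two probabilities is
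\begin{equation}\label{eq:np}
\E_{Q_n}\min\{\mathcal L_n^+,\mathcal L_n^-\}+\E_{Q_n}\Big[|\mathcal L_n^+-\mathcal L_n^-|\ \ind\big(E_n\,\triangle\,\{\mathcal L_n^+>\mathcal L_n^-\}\big)\Big].
\end{equation}
The lower limit of the first term is at least $\E\exp(-|\Delta|-\zeta^2/2)=2\Phi(-\zeta)$. Hence $\mathcal R_\ell(T;P_0,a)\geq\Phi(-\zeta)$, which proves Theorem~\ref{thm:bound}.

Theorem~\ref{thm:bin} is the case $J=1$ and $\sigma^2=1/4$, since $\zeta^2=\min\{I(\tau):\ell'\tau=a\}$. \qed

\subsection{Proof of Corollary~\ref{cor:ci}}

(i) Theorem~\ref{thm:dist} gives the length, and it bounds each one-sided error by $\alpha+o(1)$ along every convergent sequence. Passing to subsequences gives uniformity on compact sets.

Conversely, suppose that an honest interval had the shorter length. A convergent sequence together with its limit is compact. So the midpoint $T$ would satisfy $\mathcal R_\ell(T;P_0,a)\leq\alpha$ for every $a>\bar a$. For $a<\Lambda(\ell)\zeta^{2/q}$ this contradicts Theorem~\ref{thm:bound}.

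(ii) Let $\zeta^2=2s/J$ and $a=\Lambda(\ell)\zeta^{2/q}$. By Theorem~\ref{thm:dist},
\[
\mathcal M(\hat T;P_0)\leq a^2\Big\{\Big(1-\frac2q\Big)^2+\frac4{q^2\zeta^2}\Big\}=\frac{a^2}{1+\zeta^2}=m^* .
\]
For the lower bound, apply Lemma~\ref{lem:lf} to the pairs $(\tau_*,x)$, with $x$ in a finite subset of $[-1,1]$. The limit experiment is one observation from $N(x\zeta,1)$, and the rescaled target is $ax$. Projecting rescaled estimates onto $[-a,a]$ makes the truncation irrelevant once $A\geq4a^2$.

By the asymptotic minimax theorem (Le Cam, 1986), the minimax risk of a limit experiment is a lower bound for the limiting maximum risk. Taking the supremum over finite subsets, $\mathcal M(T;P_0)$ is at least $(a/\zeta)^2$ times the minimax squared-error risk for a unit-variance normal mean in $[-\zeta,\zeta]$. That risk is at least $0.8\,\zeta^2/(1+\zeta^2)$ (Donoho, Liu and MacGibbon, 1990). \qed

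\subsection{Proof of Theorem~\ref{thm:joint}}

The risk is unchanged when the target and the estimator both change sign. We may therefore replace $\ell_3$ by $-\ell_3$, so that $\ell_1+\ell_2+\ell_3=0$. Let $\tau_j$ minimize $I$ subject to $\ell_j'\tau=a_j$. By \eqref{eq:foc}, $\nabla I(\tau_j)$ is a nonzero multiple of $\ell_j$, so no two of the $\tau_j$ are parallel. By the hypothesis on $G$, the three numbers $\lambda_{\tau_j}(Z)$ are almost surely positive and distinct.

Distinct dilates of $\varphi$ are linearly independent. Indeed, by Lemma~\ref{lem:kernel} the Fourier transform of $\varphi$ is real analytic. It is nonzero and square integrable, so it is not a polynomial. Its Taylor series at zero thus has nonzero terms of infinitely many degrees $m$. A relation $\sum_jy_j\varphi(\cdot/\lambda_j)=0$ gives $\sum_jy_j\lambda_j^{J+m}=0$ for each such $m$, which forces every $y_j$ to be zero.

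It follows from \eqref{eq:cov} that the vector $(\Delta(\tau_1),\Delta(\tau_2),\Delta(\tau_3))$ has a nonsingular covariance matrix. In particular, all three coordinates are negative with positive probability.

Apply Lemma~\ref{lem:lf} to the six pairs $(\tau_j,\pm1)$, and write $\mathcal L_{n,j}^\pm$ for the likelihood ratios. Suppose that each $\ell_j'\hat\beta$ attains the bound, and let $E_{n,j}:=\{\ell_j'(\hat\beta-\beta_0)\geq0\}$. Then the second term in \eqref{eq:np} tends to zero for each $j$. Since $|\mathcal L_{n,j}^+-\mathcal L_{n,j}^-|$ has an almost surely positive limit in distribution,
\[
Q_n^n\big(E_{n,j}\,\triangle\,\{\mathcal L_{n,j}^+>\mathcal L_{n,j}^-\}\big)\to0 .
\]
Therefore
\[
Q_n^n\big(\ell_j'(\hat\beta-\beta_0)<0\text{ for }j=1,2,3\big)\ \to\ \Pr\big(\Delta(\tau_j)<0\text{ for }j=1,2,3\big)>0 .
\]
But the event on the left is empty, because the $\ell_j$ sum to zero. \qed

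\end{document}
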